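\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbf P}
\newcommand{\Fp}{\overline{\mathbf F}_p}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}

\title{On complete families of space curves and Hodge integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every characteristic $p\ge 23$ there is a non-isotrivial
family of smooth curves in $\PP^3$ with a projective base. Its members are
intersections of a quadric and a cubic, and over $\Fp$ any finite number of
them can be prescribed up to isomorphism. The base is found by maximizing a
polynomial whose coefficients are Hodge integrals in genus~$4$.
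\end{abstract}

\maketitle

\section{Introduction and main results}

For an irreducible variety $B$ over an algebraically closed field $k$, let
$\C\subset\PP^3\times B$ be a closed subscheme which is smooth over $B$ and has
connected one-dimensional fibers. We call $\C$ a \emph{family of smooth space
curves}. The family is \emph{complete} if $B$ is projective, and
\emph{isotrivial} if all its closed fibers are isomorphic as abstract curves.

Chang and Ran~\cite{CR1,CR2} began the study of complete families of smooth
space curves. They found strong restrictions on them: for nonplanar curves, such
a family depends on at most one parameter. The existence problem is recorded
in~\cite[p.~57]{HM}. The first nonconstant complete families of nonplanar curves
were found by Benoist~\cite{B2}, and all of them are isotrivial. Whether a
complete family can be \emph{non-isotrivial} has remained open; see the recent
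discussion in~\cite{B3}. Benoist also asked whether the parameter space of
smooth complete intersections of two hypersurfaces of different degrees contains
complete curves~\cite[Question~0.2]{B1}, and whether such curves cover an open
subset of it~\cite[Question~1.5]{B3}. We show that non-isotrivial complete
families exist in all characteristics $p\ge23$, and that they can be made of
complete intersections.

Let $\bM_g$ be the moduli stack of stable curves of genus $g$. The \emph{Hodge
bundle} of a family $\pi\colon\C\to B$ of stable curves is
$\EE=\pi_*\omega_{\C/B}$, and we put $\lambda_i=c_i(\EE)$. The absolute
Frobenius morphism is denoted by $F$.

\begin{theorem}\label{main}
Let $p\ge23$, and let $C_1,\dots,C_r$ be smooth nonhyperelliptic curves of genus
$4$ over $\Fp$. There exist a smooth connected projective curve $B$ over $\Fp$
and a family $\C\to B$ of smooth nonhyperelliptic curves of genus $4$ such that
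each $C_i$ is isomorphic to a fiber, and
$$
\EE\cong L^{\oplus4}
$$
for some line bundle $L$ on $B$.
\end{theorem}

The proof is given in Section~2.

The relative canonical map embeds such a family into
$\PP(\EE)\cong\PP^3\times B$. Smooth canonical curves of genus $4$ are exactly
the smooth complete intersections of a quadric and a cubic, and two of them are
isomorphic if and only if they are projectively equivalent. Taking
$C_1\not\cong C_2$, and then extending the ground field or applying an
automorphism of $\PP^3$, we obtain the following statement.

\begin{theorem}\label{space}
\textup{(a)} Over every algebraically closed field of characteristic $p\ge23$
there is a non-isotrivial complete family of smooth space curves whose members
are complete intersections of a quadric and a cubic.

\textup{(b)} Over $\Fp$, $p\ge23$, every smooth complete intersection of a
quadric and a cubic in $\PP^3$ is a member of such a family.
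\end{theorem}

In particular, for degrees $(2,3)$ in $\PP^3$ both questions of Benoist have a
positive answer over $\Fp$, $p\ge23$. Here the complete curves cover all the
closed points; we do not claim that their degrees are bounded. Our argument does
not apply in characteristic $0$ or for $p\le19$, and we leave these cases open.

Complete families of abstract curves are classically obtained by cutting the
Satake compactification with hyperplanes. This gives no control of the Hodge
bundle. We cut a flag bundle instead, and for this we need a compactification
with small boundary on which the Hodge bundle is still defined.

Let $A_g^*$ be the minimal (Satake) compactification of the moduli space $A_g$
of principally polarized abelian varieties. The Torelli morphism
$t\colon\bM_g\to A_g^*$ sends a stable curve to the Jacobian of its
normalization, and a power of $\det\EE$ is the pull-back of an ample line bundle
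on $A_g^*$, see~\cite[V.2.3]{FC}.

For a vector bundle $\E$ of rank $g$, denote by $\operatorname{Fl}(\E)$ its
bundle of complete flags. It carries universal quotients
$\E=Q_g\to Q_{g-1}\to\dots\to Q_0=0$, where $Q_i$ has rank $i$. Put
$$
x_i=c_1(Q_i)-c_1(Q_{i-1}),\qquad x(\mu)=\mu_1x_1+\dots+\mu_gx_g,
$$
and consider the open cone
$$
K_p=\{\mu\in\mathbf R^g:\ \mu_1>\dots>\mu_g,\ \ (p-1)\mu_g>\mu_1\}.
$$

\begin{theorem}\label{ext}
Let $g\ge2$ and let $p$ be an odd prime. There exist normal irreducible
projective varieties $X$ and $Y$ over $\Fp$ and a commutative diagram
$$
\begin{matrix}
X&\overset{f}{\longrightarrow}&Y\\
\big\downarrow&&\big\downarrow\rlap{$\scriptstyle\nu$}\\
\bM_g&\overset{t}{\longrightarrow}&A_g^*
\end{matrix}
$$
in which $X\to\bM_g$ is surjective and generically finite, $f$ is birational and
$\nu$ is finite, together with a vector bundle $\E$ on $Y$ such that

\textup{(a)} $f^*\E\cong F^{m*}\EE$ for some $m\ge0$, and $\det\E$ is ample;

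\textup{(b)} the class $x(\mu)$ is ample on $\operatorname{Fl}(\E)$ for every
$\mu\in K_p$.
\end{theorem}

Theorem~\ref{ext} is proved in Section~3.

Several ideas come from earlier work. Producing space curves over $\Fp$ by
trivializing a projective bundle on a finite cover, as in the theorem of Lange
and Stuhler~\cite{LS}, is the strategy of Benoist~\cite{B2}. Part~(a) of
Theorem~\ref{ext} rests on a descent theorem of Bhatt and Scholze~\cite{BS}; it
is an analogue of the extension of the Hodge bundle to the minimal
compactification at infinite $p$-adic level~\cite{S}. Positivity results related
to~(b), for flag bundles over Siegel varieties, are due to Brunebarbe, Goldring,
Koskivirta and Stroh and to Alexandre, see~\cite{A}. Complete intersection curve
classes are obtained by optimizing the volume in the work of Lehmann and
Xiao~\cite{LX}.

\section{Proof of Theorem~\ref{main}}

Take $X$, $Y$ and $\E$ as in Theorem~\ref{ext} for $g=4$, and put
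$Z=\operatorname{Fl}(\E)$. Then $\dim Y=9$ and $\dim Z=15$. We look for a curve
in $Z$ on which $x_1,\dots,x_4$ have the same degree. The first step is to find
the intersection numbers of these classes. Put
$$
P(\mu)=\prod_{i=1}^4\mu_i\prod_{i<j}(\mu_i^2-\mu_j^2),\qquad
S(\mu)=\sum_{i=1}^4\frac1{\mu_i}+\sum_{i<j}\frac2{\mu_i+\mu_j},
$$
$$
W=\sum_{i=1}^4\frac{\partial P}{\partial\mu_i}=P\cdot S.
$$
Thus $W$ is a homogeneous polynomial of degree $15$ with integer coefficients.

\begin{proposition}\label{vol}
There is a constant $c>0$ such that
$$
\int_Z x(\mu)^{15}=c\,W(\mu)\qquad\text{for all }\mu\in\mathbf R^4.
$$
\end{proposition}

\begin{proof}
By Theorem~\ref{ext}(a), the Chern numbers of $\E$ equal the corresponding Hodge
integrals over $\bM_4$, up to a common positive factor. These integrals do not
depend on the characteristic, since $\bM_4$ is smooth and proper over
$\mathbf Z$. They satisfy Mumford's relation $c(\EE)c(\EE^*)=1$,
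see~\cite[\S5]{M}. Hence integration over $Y$ defines a linear functional on the
degree $9$ part of the ring
$$
R=\mathbf Q[\lambda_1,\dots,\lambda_4]\big/
\bigl(\text{homogeneous components of }c(\EE)c(\EE^*)-1\bigr).
$$
This functional is positive on $\lambda_1^9$, because $\det\E$ is ample.

The ring $R$ is the rational cohomology ring of the ten-dimensional complex
Lagrangian Grassmannian $LG=LG(4,8)$, with $\lambda_i=c_i(U^*)$ for the
tautological subbundle $U$. Its degree $9$ part is dual to $H^2(LG,\mathbf Q)$,
and so it is one-dimensional. Our functional is therefore a positive multiple of
$\alpha\mapsto\int_{LG}\lambda_1\alpha$.

The direct image of $x(\mu)^{15}$ on the base of a flag bundle is a universal
polynomial in $\mu$ and the Chern classes. It follows that $\int_Zx(\mu)^{15}$
is a fixed positive multiple of
$$
\int_{\operatorname{Fl}(U^*)}(x_1+\dots+x_4)\,x(\mu)^{15}
=\frac1{16}\sum_{i=1}^4\frac{\partial}{\partial\mu_i}
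\int_{\operatorname{Fl}(U^*)}x(\mu)^{16}.
$$
Now $\operatorname{Fl}(U^*)$ is the complete flag variety of the group $Sp_8$.
By the Borel--Weil theorem and the Weyl dimension formula, the last integral is
a positive multiple of the product of the positive coroots evaluated at $\mu$,
that is, of $P(\mu)$.
\end{proof}

The next statement is the only place where we need $p\ge23$. Write
$\one=(1,1,1,1)$.

\begin{proposition}\label{bal}
If $p\ge23$, there are rational vectors $\mu,\mu'\in K_p$ such that the number
$$
\int_Z x_i\cdot x(\mu')\cdot x(\mu)^{13}
$$
does not depend on $i$.
\end{proposition}

\begin{proof}
Let $\mu^*$ be a point at which $W$ attains its maximum on the simplex
$$
\Delta=\{\mu_1\ge\mu_2\ge\mu_3\ge\mu_4\ge0,\ \ \mu_1+\dots+\mu_4=15\}.
$$
Then $W(\mu^*)>0$. To locate $\mu^*$, observe that
\begin{equation}\label{fact}
W(\mu)=2^6\,e_9(y)\prod_{i<j}(\mu_i-\mu_j),
\end{equation}
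where $e_9(y)$ is the ninth elementary symmetric function of the ten linear
forms $y_{ij}=(\mu_i+\mu_j)/2$, $i\le j$. The function $e_9^{1/9}$ is concave on
the positive orthant~\cite{ML}, and hence so is $\log e_9$.

We compare $\mu^*$ with the point
$$
\mu^0=(7.975,\ 4.495,\ 2.118,\ 0.412)\in\Delta.
$$
We have
$$
\frac{\partial\log P}{\partial\mu_i}
=\frac1{\mu_i}+\sum_{j\ne i}\frac{2\mu_i}{\mu_i^2-\mu_j^2},\qquad
\frac{\partial\log S}{\partial\mu_i}
=-\frac1S\Bigl(\frac1{\mu_i^2}+\sum_{j\ne i}\frac2{(\mu_i+\mu_j)^2}\Bigr).
$$
Substituting $\mu^0$ gives, with an error below $10^{-5}$ in each entry,
\begin{align*}
\nabla\log P(\mu^0)&\approx(1.01421,\ 1.03593,\ 1.11243,\ 2.18216),\\
-\nabla\log S(\mu^0)&\approx(0.01434,\ 0.03576,\ 0.11240,\ 1.18157).
\end{align*}
Therefore, in the Euclidean norm,
\begin{equation}\label{grad}
|\nabla\log W(\mu^0)-\one|<10^{-3}.
\end{equation}

Put $\delta=\mu^*-\mu^0$ and $\varphi(s)=\log W(\mu^0+s\delta)$. The function
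$\varphi$ is smooth on $[0,1]$, and $\varphi'(1)\ge0$ by the choice of
$\mu^*$. Since $\sum\delta_i=0$, inequality~\eqref{grad} gives
$\varphi'(0)\le10^{-3}|\delta|$. On the other hand, \eqref{fact} and the
concavity of $\log e_9$ yield
$$
\varphi'(0)-\varphi'(1)\ \ge\
\sum_{i<j}\frac{(\delta_i-\delta_j)^2}{(\mu^0_i-\mu^0_j)(\mu^*_i-\mu^*_j)}
\ \ge\ \frac{4|\delta|^2}{8\cdot15}.
$$
Hence $|\delta|\le0.03$. It follows that $\mu^*$ is an interior point of
$\Delta$, and that
$$
\mu_1^*\le8.005<22\cdot0.382\le(p-1)\mu_4^*.
$$
Thus $\mu^*\in K_p$. By the Lagrange condition and Euler's identity,
$\nabla W(\mu^*)=W(\mu^*)\one$.

Let $H(\mu)$ be the Hessian matrix of $W$. On the hyperplane $\one^\perp$, the
quadratic form $H(\mu^*)$ equals $W(\mu^*)$ times the Hessian form of $\log W$.
By~\eqref{fact}, it is negative definite there. Moreover,
$$
H(\mu^*)\mu^*=14\,W(\mu^*)\one,
$$
so with respect to this form $\mu^*$ is orthogonal to $\one^\perp$ and has
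positive square. Consequently $H(\mu^*)$ is invertible, and $H(\mu^*)^{-1}\one$
is a positive multiple of $\mu^*$.

If $\mu$ is rational and close enough to $\mu^*$, then both $\mu$ and
$\mu'=H(\mu)^{-1}\one$ are rational vectors of the open cone $K_p$.
Differentiating the identity of Proposition~\ref{vol} twice, we get
$$
\int_Z x_i\cdot x(\mu')\cdot x(\mu)^{13}
=\frac{c}{15\cdot14}\bigl(H(\mu)\mu'\bigr)_i=\frac c{210}.\qedhere
$$
\end{proof}

We now represent this intersection by a curve which avoids the singular and the
hyperelliptic loci.

\begin{proposition}\label{curve}
Under the assumptions of Theorem~\textup{\ref{main}}, there is a family of
smooth nonhyperelliptic curves of genus $4$ over a smooth connected projective
curve $B$ such that each $C_i$ is isomorphic to a fiber, and $F^{m*}\EE$ has a
filtration whose successive quotients are line bundles of equal degree.
\end{proposition}

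\begin{proof}
Let $N\subset A_4^*$ be the image under $t$ of the closed set of stable curves
which are singular or hyperelliptic. The hyperelliptic locus has dimension~$7$.
A singular curve is sent either to the image of $A_1\times A_3$ or of
$A_2\times A_2$, or to $A_4^*\setminus A_4$. These sets have dimensions $7$, $6$
and $6$. Thus $\dim N\le7$. As $\nu$ is finite, the inverse image $Z'\subset Z$
of $N$ has dimension at most $13$.

The polarized Jacobian of a smooth curve is indecomposable and, by Torelli's
theorem, determines the curve. Hence $t(C_i)\notin N$. Choose points
$z_i\in Z\setminus Z'$ lying over $t(C_i)$.

We use the following standard form of Bertini's theorem. Let $V\subset Z$ be an
irreducible closed subvariety of dimension at least $2$ containing all $z_i$,
and let $M$ be an ample line bundle on $Z$. For large $n$, the sections of
$M^n|_V$ vanishing at all $z_i$ embed $V\setminus\{z_1,\dots,z_r\}$ into a
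projective space. The zero set of a general such section is irreducible
by~\cite[Th\'eor\`eme~6.3]{J} (the $z_i$ cannot be isolated points of it), and
it contains no irreducible component of $V\cap Z'$.

Take $\mu$ and $\mu'$ from Proposition~\ref{bal}. The rational classes $x(\mu)$
and $x(\mu')$ are ample by Theorem~\ref{ext}(b). Starting with $V=Z$, apply the
above construction thirteen times with a multiple of $x(\mu)$ and once with a
multiple of $x(\mu')$. We obtain an irreducible projective curve $\Gamma$ which
passes through all $z_i$ and does not meet $Z'$. Its numerical class is a
positive multiple of $x(\mu')x(\mu)^{13}$, so all $x_i$ have the same degree on
$\Gamma$.

Let $B$ be the normalization of an irreducible closed curve in $X\times_Y\Gamma$
mapping onto $\Gamma$. The morphism $B\to X\to\bM_4$ defines a family of stable
curves. Its fibers are smooth and nonhyperelliptic, since
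$\Gamma\cap Z'=\varnothing$. A fiber at a point lying over $z_i$ is isomorphic
to $C_i$. Finally, the pull-back of $\E$ to $B$ is $F^{m*}\EE$, and the morphism
$B\to\Gamma\subset Z$ provides the required filtration.
\end{proof}

The last step is a special case of the results of~\cite{LS}. We include the
argument.

\begin{proposition}\label{triv}
Let $E$ be a vector bundle on a smooth connected projective curve $B$ over
$\Fp$. Suppose that $F^{m*}E$ has a filtration whose successive quotients are
line bundles of equal degree. Then the pull-back of $E$ to some smooth connected
finite cover of $B$ is a direct sum of copies of one line bundle.
\end{proposition}

\begin{proof}
Since the ground field is perfect, $F^m$ becomes a finite morphism of curves
over $\Fp$ after twisting the structure map of its source. So we may assume that
$m=0$.

A line bundle of degree zero on a curve over $\Fp$ has finite order, and
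therefore becomes trivial on a finite cover. After passing to a cover, we may
thus assume that all successive quotients are isomorphic to one line bundle $L$.
Then $E\otimes L^{-1}$ is an iterated extension of copies of $\OO_B$.

Every class in $H^1(B,\OO_B)$ vanishes on a finite cover. Indeed, this space is
the sum of a subspace killed by a power of $F$ and a subspace spanned by
$F$-invariant classes, and an invariant class is killed by an Artin--Schreier
cover. Hence the extensions can be split one after another.
\end{proof}

Apply Proposition~\ref{triv} to the Hodge bundle of the family constructed in
Proposition~\ref{curve}. The Hodge bundle commutes with base change, so the
pull-back of this family to the resulting cover has all the properties stated in
Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{ext}}

Fix an integer $n\ge3$ prime to $p$. Let $A_{g,n}$ be the moduli space over
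$\Fp$ of principally polarized abelian varieties with a symplectic level $n$
structure. We recall the necessary facts from~\cite[IV.6, V.2, V.5]{FC}.

The minimal compactification $A_{g,n}^*$ is finite over $A_g^*$. It is
stratified by copies of the fine moduli spaces $A_{h,n}$, $0\le h\le g$. There
is a projective toroidal compactification $\overline A_{g,n}\to A_{g,n}^*$
carrying a semiabelian scheme $G$ that extends the universal abelian scheme.
Over the reduced inverse image of a stratum $A_{h,n}$, the scheme $G$ is an
extension of an abelian scheme by a torus. This abelian scheme is the pull-back
of the universal one on $A_{h,n}$.

\begin{proposition}\label{fib}
There exist a normal irreducible projective variety $X$, a surjective
generically finite morphism $X\to\bM_g$, and a morphism $X\to A_{g,n}^*$ lifting
$t$, such that $\EE$ is trivial on each reduced connected component of each
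geometric fiber of $X\to A_{g,n}^*$.
\end{proposition}

\begin{proof}
By~\cite{DM}, the stack $\bM_g$ is irreducible and receives a surjective
generically finite morphism from a normal irreducible projective variety $X$.
The generalized Jacobians form a semiabelian scheme $J$ over $X$, and $\EE$ is
its bundle $\omega_J$ of invariant differentials. The Verschiebung
$J^{(p)}\to J$ induces a linear map $v\colon\EE\to F^*\EE$. Consider the closed
subscheme
$$
\Lambda=\{s:\ F^*s=v(s)\}
$$
of the total space of $\EE$. In a local basis its equations are
$s_i^p=\sum_jv_{ij}s_j$, $1\le i\le g$. Thus $\Lambda$ is finite and flat over
$X$, and its formation commutes with base change.

Replace $X$ by its normalization in a finite extension of its function field. We
choose the extension so that all points of the generic fiber of $\Lambda$ are
rational and the generic fiber of $J$ has a symplectic level $n$ structure. Then
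replace $X$ by the normalized graph of the resulting rational map to
$\overline A_{g,n}$. We now have morphisms
$$
X\to\overline A_{g,n}\to A_{g,n}^*.
$$
The pull-back of $G$ is $J$, since a semiabelian scheme over a normal base is
determined by its generic fiber~\cite[I.2.7]{FC}.

By flatness, each reduced irreducible component of $\Lambda$ dominates $X$. It
is finite and birational over the normal variety $X$, and hence is a section.
Therefore every geometric point of $\Lambda$ lies on a global section of $\EE$
satisfying $F^*s=v(s)$.

Let $\Phi$ be a reduced connected component of a geometric fiber of
$X\to A_{g,n}^*$. Over $\Phi$, the scheme $J$ is an extension of a constant
abelian scheme $A$ by a torus $T$ of some rank $d$. This gives an exact sequence
\begin{equation}\label{seq}
0\to\omega_A\to\EE|_\Phi\to\omega_T\to0
\end{equation}
compatible with $v$. Here $\omega_A$ is trivial, and
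$v\colon\omega_T\to F^*\omega_T$ is an isomorphism.

Choose a closed point $z\in\Phi$. Its residue field is algebraically closed, and
$v$ defines a $p^{-1}$-linear operator on the fiber $\EE_z$. This fiber is the
direct sum of a subspace on which the operator is nilpotent and a subspace
spanned by fixed vectors. The first summand maps to zero in $\omega_{T,z}$. The
fixed vectors are the points of $\Lambda$ over $z$. Consequently there are
global sections $s^1,\dots,s^d$ of $\EE$, satisfying $F^*s^j=v(s^j)$, whose
images form a basis of $\omega_{T,z}$.

Let $a$ be the exterior product of their images in $\det\omega_T$. In a local
trivialization, $a^p=ua$ for a unit $u$. So the zero set of $a$ is both open and
closed in $\Phi$, and hence empty. Thus our sections trivialize $\omega_T$ and
split~\eqref{seq}, and $\EE|_\Phi$ is trivial.
\end{proof}

Let $X\overset f\to Y\to A_{g,n}^*$ be the Stein factorization, and let
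$\nu\colon Y\to A_g^*$ be the induced finite morphism. The variety $Y$ is
normal, irreducible and projective. The morphism $f$ has geometrically connected
fibers, and it is birational by Torelli's theorem.

We now apply the following theorem of Bhatt and
Scholze~\cite[Theorem~6.13]{BS}. \emph{Given a proper, surjective, perfectly
finitely presented morphism of quasi-compact quasi-separated perfect schemes
with connected geometric fibers, a vector bundle on the source descends to the
target if and only if it is trivial on all geometric fibers.}

The geometric fibers of the perfection $f_{\rm perf}$ are the perfections of the
reduced geometric fibers of $f$. By Proposition~\ref{fib}, the pull-back of
$\EE$ to $X_{\rm perf}$ therefore descends to $Y_{\rm perf}$. Both the descended
bundle and the isomorphism of its pull-back with $\EE$ are defined at a finite
stage of the Frobenius tower. In other words, there are $m\ge0$ and a vector
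bundle $\E$ on $Y$ with $f^*\E\cong F^{m*}\EE$.

Since $f_*\OO_X=\OO_Y$, the map $f^*$ is injective on Picard groups. Hence a
power of $\det\E$ is the pull-back of an ample line bundle under $\nu$, and so
$\det\E$ is ample. This proves~(a).

In characteristic $p$ the Hodge bundle may have quotients of negative degree, as
in the examples of Moret-Bailly~\cite{MB}. To prove~(b), we bound this degree
from below.

\begin{proposition}\label{neg}
For any family $\pi\colon\C\to B$ of stable curves over a smooth connected
projective curve in odd characteristic $p$, and any quotient bundle $Q$ of
$\EE$, one has
$$
\deg\EE+(p-2)\deg Q\ge0.
$$
\end{proposition}

\begin{proof}
For a vector bundle $E$ on $B$, let $\sigma(E)$ be the maximal degree of a
subsheaf of $E$, the zero subsheaf included. The function $\sigma$ is monotone
under inclusions and subadditive in short exact sequences. Moreover,
$$
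\sigma(F^*E)\ge p\,\sigma(E),\qquad \sigma(E)=\deg E+\sigma(E^*),
$$
where the second relation follows by passing from a subbundle to its
annihilator.

Put $\mathcal H=R^1\pi_*[\OO_\C\overset d\to\omega_{\C/B}]$. Since
$\pi_*\OO_\C=\OO_B$ and $R^1\pi_*\OO_\C=\EE^*$, there is an exact sequence
$$
0\to\EE\to\mathcal H\to\EE^*.
$$
In particular, $\mathcal H$ is a vector bundle and
$\sigma(\mathcal H)\le\sigma(\EE)+\sigma(\EE^*)$.

The relative Frobenius morphism $\C\to\C^{(p)}$ maps $\OO_{\C^{(p)}}$ into
$\ker d$. It therefore induces an $\OO_B$-linear map $F^*\EE^*\to\mathcal H$. On
a nodal curve $C$ over an algebraically closed field, a function with zero
differential is a $p$th power. So $\ker d=\OO_{C^{(p)}}$, and $H^1(\ker d)$
injects into the first hypercohomology group of $[\OO_C\to\omega_C]$. Applying
this to the geometric generic fiber, we see that $F^*\EE^*\to\mathcal H$ is
injective. Thus
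$$
p\,\sigma(\EE^*)\le\sigma(\mathcal H)\le\sigma(\EE)+\sigma(\EE^*)
=\deg\EE+2\sigma(\EE^*).
$$
It remains to note that $-\deg Q\le\sigma(\EE^*)$.
\end{proof}

Let $\lambda=x_1+\dots+x_g$ be the pull-back of $c_1(\E)$ to
$\operatorname{Fl}(\E)$. Any irreducible closed curve in $\operatorname{Fl}(\E)$
is the image of a smooth projective curve $B$ whose map to $Y$ lifts to $X$. The
lift defines a family of stable curves over $B$. The pull-back of $\E$ to $B$ is
the Hodge bundle of the base change of this family by $F^m$. Hence
Proposition~\ref{neg} shows that the classes $c_1(Q_i)+\lambda/(p-2)$ are nef.
The identity
$$
x(\mu)=\sum_{i=1}^{g-1}(\mu_i-\mu_{i+1})
\Bigl(c_1(Q_i)+\frac{\lambda}{p-2}\Bigr)
+\frac{(p-1)\mu_g-\mu_1}{p-2}\,\lambda
$$
now implies that $x(\mu)$ is nef for every $\mu\in K_p$.

Fix $\mu\in K_p$. As $K_p$ is open, $x(\mu)-\varepsilon\lambda$ is nef for small
$\varepsilon>0$. As $\mu_1>\dots>\mu_g$, the class $x(\mu)$ is relatively ample
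over $Y$, so $x(\mu)+b\lambda$ is ample for large $b$. The class $x(\mu)$ is a
combination of these two classes with positive coefficients, and hence it is
ample. This proves~(b) and completes the proof of Theorem~\ref{ext}.\qed

\end{document}
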